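\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{On a hybrid triple ergodic average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T,S$ be commuting invertible measure-preserving transformations of a probability space. We prove that the averages
$$\frac1N\sum_{n=1}^N f(T^{an}\omega)\,g(T^{bn}\omega)\,h(S^{P(n)}\omega)$$
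converge almost everywhere for all bounded $f,g,h$, all distinct nonzero integers $a,b$ and every integer polynomial $P$ of degree at least three. This answers Bergelson's question on pointwise convergence for a family in which
\begin{itemize}
\item a \emph{resonant} pair $(an,bn)$ produces modulation invariance, and
\item a \emph{curved} iterate $P(n)$ produces major and minor arcs.
\end{itemize}
The proof has two parts:
\begin{itemize}
\item a \emph{single scale analysis}, which extracts a power saving from the curvature;
\item a \emph{multi-scale analysis}, which shows that the resonant pair fluctuates only along a sparse family of intervals and so carries the saving to all scales.
\end{itemize}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $T,S$ be commuting invertible measure-preserving transformations of a probability space $(X,\mu)$. Fix distinct nonzero integers $a,b$ and a polynomial $P(n)=p_dn^d+\dots+p_0\in\Z[n]$ of degree $d\ge3$. This paper concerns the \emph{hybrid triple ergodic averages}
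\begin{equation}\label{avg}
\bA_N(f,g,h)(\omega):=\frac1N\sum_{n=1}^N f(T^{an}\omega)\,g(T^{bn}\omega)\,h(S^{P(n)}\omega).
\end{equation}
We take the word \emph{hybrid} from Benea, Bernicot and Lie \cite{BBL}. It refers to two competing features.
\begin{itemize}
\item \textbf{(P1)} \emph{Resonance.} For every unimodular eigenfunction $\phi$ of $T$,
$$|\bA_N(\phi^bf,\phi^{-a}g,h)|=|\bA_N(f,g,h)|.$$
Hence no frequency of $f$ or $g$ can be discarded as a minor arc.
\item \textbf{(P2)} \emph{Curvature.} The iterate $P(n)$ singles out those frequencies of $h$ that are close to rationals with small denominator.
\end{itemize}

\subsection{Main results}

\begin{theorem}[\textsf{Pointwise convergence}]\label{main}
For all $f,g,h\in L^\infty(\mu)$ the averages \eqref{avg} converge $\mu$-almost everywhere. The same holds for $(f,g,h)\in L^{q_1}\times L^{q_2}\times L^{q_3}$ whenever $\frac1{q_1}+\frac1{q_2}+\frac1{q_3}<1$.
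\end{theorem}

Let $\mathcal K$ be the rational Kronecker factor of $S$, that is, the $\sigma$-algebra generated by the sets invariant under some power of $S$. The substance of Theorem \ref{main} is the next result.

\begin{theorem}[\textsf{A pointwise characteristic factor}]\label{char}
If $f,g,h\in L^\infty(\mu)$ and $\E(h|\mathcal K)=0$, then $\bA_N(f,g,h)\to0$ almost everywhere.
\end{theorem}

In particular, if $S$ is totally ergodic, the limit of \eqref{avg} is $\int h\,d\mu$ times the limit of the double averages of $f$ and $g$.

\begin{remark}[\textsf{Scope}]
We make no mixing or spectral assumption. The cases $a=b$ and $ab=0$ are covered by \cite{KMPWW}. We do not treat $d=2$. There the identity $x^2-2(x+n)^2+(x+2n)^2=2n^2$ creates a further resonance, and Lemma \ref{phase} below is false.
\end{remark}

\subsection{Main ideas and structure of the paper}

The authors of \cite{BBL} bound a hybrid trilinear Hilbert transform by working at two resolutions. Inside one time-frequency region of large area, a \emph{super-Heisenberg tile}, they obtain decay from curvature through an estimate of bilinear Hilbert--Carleson type. They then treat the data in each region as a single vector in $\ell^2$ and sum over the regions by a modulation invariant argument. We follow this scheme. Our super-Heisenberg tiles consist of an interval together with an arbitrary translate of the set of rationals with bounded denominator.

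Section \ref{s2} splits $h$ into a minor arc, an oscillatory and an arithmetic component, and deduces the main results from one estimate for each.

\subsubsection{\underline{Part I. High resolution}}
Section \ref{s3} proves an inverse theorem with polynomial bounds on $\Z^2$. Its core is Lemma \ref{phase}, a discrete counterpart of the single scale estimates of \cite{BBLV} and of the level set analysis in \cite{BBL}. The passage from that lemma to the theorem uses the degree lowering method of Peluse \cite{Pe} and Peluse--Prendiville \cite{PP}. Section \ref{s4} shows that the arithmetic saving survives when the range of $n$ varies along the orbit of $S$.

\subsubsection{\underline{Part II. Low resolution}}
The weight $h(S^{P(n)}\omega)$ depends on $\omega$, and the period of its major arc part can far exceed $N$. Theorem \ref{stab} therefore controls the resonant pair against \emph{all} major arc weights at once. In place of tile selection we use nearest point projections onto balls of a Wiener type algebra. These reduce each piece of the average to a bounded martingale in a Hilbert space.

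The decomposition by size of spectrum goes back to Bourgain \cite{B2}. The projections are related to those in \cite{NOT} and to the Hahn--Banach decompositions in \cite{Go}. Sections \ref{s6} and \ref{s7} apply Theorem \ref{stab} to the two major arc components, the second with the help of Bourgain's entropy method \cite{B1}.

\subsection{Historical background and context}

Bergelson \cite[Question 9]{Ber} asked whether the averages $\frac1N\sum_{n\le N}\prod_i f_i(T_i^{P_i(n)}\omega)$ converge almost everywhere for commuting $T_i$ and arbitrary integer polynomials $P_i$. This is a case of the Furstenberg--Bergelson--Leibman conjecture. Convergence in norm is due to Walsh \cite{W}. The pointwise results fall into three groups.
\begin{itemize}
\item \textbf{(I)} \emph{The resonant regime.} Bourgain \cite{B2} treated the pair $(T^{an},T^{bn})$; see \cite{DOP,BD} for variational bounds. Fornal and Krause \cite{FK} added a fixed arithmetic weight, such as the von Mangoldt function, whose coefficients at fractions with denominator $q$ decay like $q^{-1+o(1)}$. The preprint \cite{OA} announces convergence for longer linear progressions when $T$ is mixing.
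\item \textbf{(II)} \emph{The non-resonant regime.} Bourgain \cite{B1} treated one polynomial, and Krause, Mirek and Tao \cite{KMT} treated $(T^n,T^{P(n)})$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} answered Bergelson's question for polynomials of \emph{distinct degrees}. We use the general form of their major arc decomposition.
\item \textbf{(III)} \emph{The hybrid regime.} Huang, Shao and Xiao \cite{HSX} proved an analogue of Theorem \ref{main} for flows, where rational frequencies play no role. At a single scale, the pattern $x,x+n,x+2n,x+n^3$ was analysed by Kuca \cite{Ku} in finite fields and by Bychawski, G{\l}owacki and Spyrydonov \cite{BGS} in $\Z$. Theorem \ref{inv} is a two-dimensional version of the inverse theorem of \cite{BGS}, and its proof has the same outline. The additional point is that our frequencies may depend on the first coordinate.
\end{itemize}
To our knowledge, the literature contains no pointwise theorem for arbitrary commuting transformations in which a resonant pair occurs together with a nonlinear polynomial iterate.

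\section{A preliminary discretization: the three components}\label{s2}

\subsection{Preparatives: notation and quoted results}

We write $e(u)=e^{2\pi iu}$, $e_\theta(u)=e(\theta u)$ and $[N]=\{1,\dots,N\}$. The symbol $\E$ denotes an average, and $\|\alpha\|$ is the distance from a real number $\alpha$ to $\Z$. Intervals consist of integers, and $L^p(J)$ carries the normalized counting measure. Put
$$\widehat F_J(\theta)=\E_JFe_{-\theta},\qquad \|F\|_{u(J)}=\sup_\theta|\widehat F_J(\theta)|.$$
For $h$ on $\Z^2$ let $h_x=h(x,\cdot)$, and write $\widehat h_{x,J}$ for the coefficients of $h_x$ on $J$. Implicit constants may depend on $a,b,P$, on the number $\nu$ fixed below, and on exponents such as $p$ and $\ep$. The letter $R$ denotes a sufficiently large power of two.

Let $\Theta(D)$ be the set of rationals modulo $1$ with denominator at most $D$. Let $\cP(D)$ be the span of the $e_\theta$ with $\theta\in\Theta(D)$. Its elements are periodic, and $\|w\|_p$ is their normalized $L^p$ norm over a period. Set
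$$\Pi^D_JF=\sum_{\theta\in\Theta(D)}\widehat F_J(\theta)e_\theta .$$
We use constantly that $|\E_Je_\theta|\le q/|J|$ if $\theta\neq0$ has denominator $q$. For $w\in\cP(D)$, even $p$ and $|J|\ge2D^{2p}$ we thus have
\begin{equation}\label{basic}
\|w\|_\infty\le\sum_\theta|\widehat w(\theta)|\le D\|w\|_2,\qquad
\tfrac12\|w\|_p^p\le\|w\|^p_{L^p(J)}\le\tfrac32\|w\|_p^p,
\end{equation}
and consequently $\|\Pi_J^DF\|_2\le2\|F\|_{L^2(J)}$. On $\Z^2$ we define
$$A_N(f,g,h)(x,y)=\E_{n\in[N]}f(x+an,y)\,g(x+bn,y)\,h(x,y+P(n)).$$

Besides Bourgain's double recurrence theorem \cite{B2} and his $L^p$ maximal inequality for polynomial averages, $p>1$ \cite{B1}, we quote three results. In the first two, $0<\delta<\frac12$ and $N\ge\delta^{-C}$ with $C$ large.

\smallskip
\noindent\textbf{(Q1)} \cite[Proposition 4.3 and Lemma 4.5]{GT}. Let $\phi(n)=\sum_{j\le d}\phi_jn^j$ be a real polynomial.
\begin{itemize}
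\item[(a)] If $|\sum_{n\in Z}e(\phi(n))|\ge\delta N$ for an interval $Z\subset[N]$, there is a positive integer $q\le\delta^{-O(1)}$ with $\|q\phi_j\|\le\delta^{-O(1)}N^{-j}$ for all $j\ge1$.
\item[(b)] If $\|\phi(n)\|\le\varepsilon\le\delta^C$ for $\delta N$ values $|n|\le N$, there is such a $q$ with $\|q\phi_j\|\le\varepsilon\delta^{-O(1)}N^{-j}$ for all $j\ge1$.
\end{itemize}

\noindent\textbf{(Q2)} \cite[Theorem 1.6]{KKL}. Let $\Delta_ku(y)=u(y)\overline{u(y+k)}$, iterated when $k\in\Z^s$. For a finite set $E\subset\Z$ put
$$\|u\|_{E,s}^{2^s}=\E_{k,k'\in E^s}\sum_y\Delta_{k-k'}u(y).$$
There is $s\ge2$, depending only on $d$, with the following property. If $1$-bounded functions supported in a square of side $O(N^d)$ satisfy $|\sum f_0A_N(f,g,h)|\ge\delta N^{2d}$, then
$$\sum_x\|h_x\|_{E,s}^{2^s}\gtrsim\delta^{O(1)}N^{2d},\qquad E=p_d\cdot[-N^d,N^d].$$

\noindent\textbf{(Q3)} The Ionescu--Wainger theorem for canonical fractions (\cite{KMPWW}; see \cite[Theorem 1.9]{KMSZ}). Let $p$ be even and $\ep>0$. Let $m$ be an $L^p(\R)$ multiplier of norm $O(1)$ supported in $|\beta|\le(4pR^p)^{-1}$. Then $\sum_{\theta\in\Theta(R)}m(\cdot-\theta)$ is an $\ell^p(\Z)$ multiplier of norm $O(R^\ep)$.

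\smallskip
With $\|u\|_{U^s}^{2^s}=\sum_{k\in\Z^s}\sum_y\Delta_ku(y)$, we also have
\begin{equation}\label{mono}
\|u\|_{E,s}^{2^s}\le|E|^{-s}\|u\|_{U^s}^{2^s}\qquad(s\ge2).
\end{equation}
Indeed, the Fej\'er weights can be replaced one at a time by their upper bound $1/|E|$, since the sum over the other variables is nonnegative.

\begin{lemma}[\textsf{Local multiplier bound}]\label{IW}
If $p$ is even, $\ep>0$ and $|J|\ge R^{3p}$, then $\|\Pi^R_JF\|_p\lesssim R^\ep\|F\|_{L^p(J)}$.
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth bump equal to $1$ on $[-1,1]$. Let $k$ be the convolution of $|J|^{-1}\psi(\cdot/|J|)$ with a standard approximate identity whose Fourier transform is supported in $|\beta|\le(4pR^p)^{-1}$. Then $\|k\|_1\lesssim1$, and $|J|k(u)=1+O(R^p/|J|)$ for $|u|\le|J|$. The operator in (Q3) with $m=\widehat k$ has kernel $k\sum_{\theta\in\Theta(R)}e_\theta$. On $J$, it maps $F1_J$ to $\Pi_J^RF+O(R^{p+2}|J|^{-1}\|F\|_{L^1(J)})$. Now use \eqref{basic}.
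\end{proof}

\begin{lemma}[\textsf{The resonant pair at one scale}]\label{3ap}
Let $F,G$ be supported in an interval $I$, with $L^2(I)$ norms $O(1)$. Let $Z$ be an arithmetic progression with $|Z|\le|I|$, and let $\tau\in\R$. Then
$$\sum_{x\in I}\Big|\sum_{n\in Z}e(\tau n)F(x+an)G(x+bn)\Big|\lesssim|I|^2\min\big(\|F\|_{u(I)},\|G\|_{u(I)}\big)^{2/3}.$$
\end{lemma}

\begin{proof}
Remove the absolute values with a $1$-bounded function $c$ on $I$, and let $0<\rho\le1$. Convolve $1_Z$ with the uniform measure on $\lceil\rho|Z|\rceil$ consecutive multiples of the step of $Z$, starting at $0$. The result $\psi$ satisfies $\|\psi-1_Z\|_{\ell^1}\le2\rho|Z|$ and $\|\widehat\psi\|_{L^1}\le\rho^{-1/2}$. Replacing $1_Z$ by $\psi$ costs $O(\rho|I|^2)$.

For real $\tau'$, Poisson summation expresses $\sum_{x,n\in\Z}c(x)e(\tau'n)F(x+an)G(x+bn)$ as the mean of $\widehat F(\xi)\widehat G(\xi')\widehat c(-\xi-\xi')$ over the coset $a\xi+b\xi'+\tau'\in\Z$. Each of $\xi$, $\xi'$, $\xi+\xi'$ is uniformly distributed there, so the mean is $O(|I|^2\|F\|_{u(I)})$. The total is therefore $O((\rho+\rho^{-1/2}\|F\|_{u(I)})|I|^2)$. Optimize in $\rho$, and argue symmetrically for $G$.
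\end{proof}

\subsection{The decomposition}

Fix a dyadic rational $\nu>0$, small in terms of $a,b,P$. Outside Part I, $\ell$ is a large power of two and $N=\nu\ell$. Thus $|an|,|bn|\le\ell/8$ and $|P(n)|\le\ell^d/4$ for $n\in[N]$.

A point is \emph{central} in an interval if it lies in the middle half. Let $\chi_\ell(x,y)=1$ if $x$ and $y$ are central in their dyadic intervals of lengths $\ell$ and $\ell^d$ respectively, and let $\chi_\ell(x,y)=0$ otherwise.

Let $c_0,p_0$ be the constants of Theorem \ref{inv} (from now on $p_0$ denotes this exponent), and put $\kappa=\lceil50d/c_0\rceil$. Let $C_*$ be a large integer, chosen after all other constants. For $\ell\ge R^{C_*}$ and $1$-bounded $h$ on $\Z^2$ define
$$h_{R,\ell}(x,y)=\Pi_J^Rh_x(y),\qquad J\ni y\text{ dyadic},\quad|J|=\ell^dR^{-\kappa}.$$
Then $h_{2R,\ell}-h_{R,\ell}=h^{osc}_{R,\ell}+h^{ar}_{R,\ell}$. Here, for dyadic $J$ of length $\ell^d(2R)^{-\kappa}$ with ancestor $J^+$ of length $\ell^dR^{-\kappa}$, the two components coincide on $\{x\}\times J$ with
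\begin{equation}\label{W}
W^{osc}_{x,J}=(\Pi_J^R-\Pi^R_{J^+})h_x\qquad\text{and}\qquad W^{ar}_{x,J}=(\Pi_J^{2R}-\Pi_J^R)h_x .
\end{equation}

\subsection{The three components: statements}

Let $f,g,h$ be $1$-bounded on $\Z^2$. Let $\E_*$ be the average over a dyadic box $I_*\times J_*$ with $|J_*|=|I_*|^d$. In the next three statements $\ell$ lies in the range $R^{C_*}\le\ell\le|I_*|$, and $c>0$ depends only on $a,b,P$.

\begin{theorem}[\textsf{Minor arcs}]\label{minor}
For each $\ell$, $\ \E_*|A_N(f,g,h-h_{R,\ell})|\lesssim R^{-c}$.
\end{theorem}

\begin{theorem}[\textsf{Oscillatory component}]\label{osc}
$\E_*\max_\ell\chi_\ell|A_N(f,g,h^{osc}_{R,\ell})|\lesssim R^{-c}$.
\end{theorem}

\begin{theorem}[\textsf{Arithmetic component}]\label{ar}
$\E_*\max_\ell\chi_\ell|A_N(f,g,h^{ar}_{R,\ell})|\lesssim R^{-c}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{char}]
Let $R(\ell)$ be the largest power of two with $R(\ell)^{C_*}\le\ell$; each value is taken $O(1)$ times. Fix a large power of two $R_0$ and write
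$$h-h_{R_0,\ell}=(h-h_{R(\ell),\ell})+\sum_{R_0\le R<R(\ell)}(h^{osc}_{R,\ell}+h^{ar}_{R,\ell}).$$
Summing Theorem \ref{minor} over $\ell$ and the other two theorems over $R$, we get
\begin{equation}\label{fin}
\E_*\max_{R_0^{C_*}\le\ell\le|I_*|}\chi_\ell|A_N(f,g,h-h_{R_0,\ell})|\lesssim R_0^{-c}.
\end{equation}

Now let $f,g,h$ be $1$-bounded on $X$. We apply \eqref{fin} to the function $(x,y)\mapsto f(T^xS^y\omega)$ and its analogues for $g,h$. Where $\chi_\ell=1$, the contribution of $h_{R_0,\ell}$ is at most $G_\ell(T^xS^y\omega)$, with
$$G_\ell(\omega)=R_0^\kappa\sum_{\theta\in\Theta(R_0)}\ \max_{Z\subset[-\ell^d,\ell^d]}\ell^{-d}\Big|\sum_{j\in Z}h(S^j\omega)e(-\theta j)\Big|$$
and $Z$ ranging over intervals. Let $F=\max_\ell(|\bA_N(f,g,h)|-G_\ell)_+$, the maximum being attained at $\ell(\omega)$. Since $\E_*\chi_\ell=\frac14$ for every $\ell$, invariance of $\mu$ gives
$$\frac14\int F\,d\mu=\int\E_*\,\chi_{\ell(T^xS^y\omega)}(x,y)\,F(T^xS^y\omega)\,d\mu(\omega)\lesssim R_0^{-c}.$$
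As $\E(h|\mathcal K)=0$, Birkhoff's theorem for the powers of $S$ shows that $G_\ell\to0$ almost everywhere. Let $|I_*|\to\infty$ and then $R_0\to\infty$. We obtain $\bA_{\nu\ell}\to0$ almost everywhere.

Finitely many of the sequences $(\nu\ell)_\ell$ together have consecutive ratios as close to $1$ as we wish. The functions are bounded, so the full sequence tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $h$ is $S^q$-invariant, then $n\mapsto h(S^{P(n)}\omega)$ has period $q$. Convergence then follows from the double recurrence theorem for $T^q$. Such functions are dense in $L^2(\mathcal K)$, so the maximal inequality of \cite{B1} gives convergence for all bounded $\mathcal K$-measurable $h$. Theorem \ref{char} handles $h-\E(h|\mathcal K)$.

For unbounded functions choose $r_i<q_i$ with $\sum1/r_i=1$. H\"older's inequality in $n$ and the maximal inequalities in $L^{q_i/r_i}$ bound $\sup_N|\bA_N|$, and we conclude by density.
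\end{proof}

\part{HIGH RESOLUTION: THE SINGLE SCALE ANALYSIS}

\section{The single scale estimate (I): an inverse theorem and the minor arcs}\label{s3}

\begin{theorem}[\textsf{Inverse theorem}]\label{inv}
There are $c_0\in(0,1)$ and an even $p_0\ge8$ with the following property. Let $1\le Y\le N$, let $\ell'\le N^d/Y$ be a power of two, and let $f,g$ be $1$-bounded. Assume that for every $x$ and every dyadic $J$ of length $\ell'$,
$$\|h_x\|_{L^{p_0}(J)}\le1,\qquad\max_{\theta\in\Theta(Y)}|\widehat h_{x,J}(\theta)|\le Y^{-1}.$$
Then for all intervals $I,J'$,
$$\sum_{I\times J'}|A_N(f,g,h)|\lesssim Y^{-c_0}(|I|+N)(|J'|+N^d).$$
\end{theorem}

In this section $\delta$ is small and $N\ge\delta^{-C}$. A quantity is \emph{large} if it is $\gtrsim\delta^{O(1)}$. A real number $\alpha$ is \emph{$K$-major at scale $Q$} if $\|q\alpha\|\le K/Q$ for some positive integer $q\le K$. It is \emph{major} if this holds with $K\lesssim\delta^{-O(1)}$. For each fixed $C'$, the major numbers are covered modulo $1$ by $\delta^{-O(1)}$ intervals of length $\delta^{C'}/Q$.

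\subsection{A level set analysis}

\begin{lemma}[\textsf{Variable frequencies are major}]\label{phase}
Let $E$ be a set of integers of diameter $O(N)$, let $\alpha:E\to\R$, and let $F,G$ be $1$-bounded. If
$$\sum_{x\in E}\big|\E_{n\in[N]}F(x+an)G(x+bn)e(\alpha(x)P(n))\big|\ge\delta N,$$
then $\alpha(x)$ is major at scale $N^d$ for at least $\delta N/2$ points $x\in E$.
\end{lemma}

\begin{proof}
It suffices to find one such point. Indeed, if there were fewer than $\delta N/2$, we could delete them from $E$ and argue with $\delta/2$.

Apply Cauchy--Schwarz in $x+an$ and then in $x+bn$ to remove $F$ and $G$. We obtain $\gtrsim\delta^{O(1)}N^3$ triples $(x,k,m)$, with $k,m=O(N)$, such that $x$, $x-ak$, $x-bm$ and $x-ak-bm$ lie in $E$ and the following holds. With $\alpha_0,\dots,\alpha_3$ the values of $\alpha$ at these points, the phase
$$\alpha_0P(n)-\alpha_1P(n+k)-\alpha_2P(n+m)+\alpha_3P(n+k+m)$$
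has exponential sum $\gtrsim\delta^{O(1)}N$ over a subinterval of $[N]$. Put $s_0=\alpha_0-\alpha_1-\alpha_2+\alpha_3$ and $s_j=-\alpha_1k^j-\alpha_2m^j+\alpha_3(k+m)^j$ for $j=1,2$. The coefficients of $n^d$, $n^{d-1}$ and $n^{d-2}$ are
$$p_ds_0,\qquad dp_ds_1+p_{d-1}s_0,\qquad\tbinom d2p_ds_2+(d-1)p_{d-1}s_1+p_{d-2}s_0 .$$
As $d\ge3$, (Q1a) applies to all three. Hence $\|qs_j\|\le\delta^{-O(1)}N^{j-d}$ for $j=1,2$ and some $q\le\delta^{-O(1)}$. By pigeonholing we may take $q$ independent of the triple. It follows that
$$s_2-ks_1=(\alpha_3-\alpha_2)m^2+k(\alpha_2+\alpha_3)m$$
satisfies $\|q(s_2-ks_1)\|\le\delta^{-O(1)}N^{2-d}$.

With $z=x-bm$ we have $\alpha_2=\alpha(z)$ and $\alpha_3=\alpha(z-ak)$, and these do not involve $m$. So for a large proportion of pairs $(z,k)$, (Q1b) applies in the variable $m$. It gives $q'\le\delta^{-O(1)}$ with
$$\|q'(\alpha_3-\alpha_2)\|\le\delta^{-O(1)}N^{-d},\qquad\|q'k(\alpha_2+\alpha_3)\|\le\delta^{-O(1)}N^{1-d}.$$
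Thus $\|2q'k\alpha(z)\|\le\delta^{-O(1)}N^{1-d}$. Fix $z\in E$ and $q'$ for which this holds for a large proportion of $k$, and apply (Q1b) in $k$.
\end{proof}

\subsection{Degree lowering}

Put $Q=N^d$. For $f_0$ supported in a box $\mathsf B$ of dimensions $O(N)\times O(Q)$, let
$$\Lambda(f_0,f,g,h)=(NQ)^{-1}\sum_{x,y}f_0\,A_N(f,g,h).$$

\begin{lemma}\label{dual}
If the four functions are $1$-bounded and $|\Lambda(f_0,f,g,h)|$ is large, then there is an $\alpha$, major at scale $Q$, for which
$$(NQ)^{-1}\sum_{(x,y)\in\mathsf B}\big|\E_{n\in[N]}f(x+an,y)g(x+bn,y)e(\alpha P(n))\big|$$
is large.
\end{lemma}

\begin{proof}
Let $F_{x,n}(y)=f_0(x,y)f(x+an,y)g(x+bn,y)$ and $D(x,y)=\E_nF_{x,n}(y-P(n))$. By Cauchy--Schwarz, $\Lambda(f_0,f,g,\overline D)=(NQ)^{-1}\sum|D|^2$ is large. Truncate $f,g$ to a box comparable to $\mathsf B$, and place $N^{d-1}$ well separated horizontal translates of the four functions side by side. Then (Q2) and \eqref{mono} show that, for some $s\ge2$,
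\begin{equation}\label{Us}
N^{-1}Q^{-s-1}\sum_x\|D_x\|_{U^s}^{2^s}\quad\text{is large.}
\end{equation}
We claim that \eqref{Us} for $s=m+2\ge3$ implies \eqref{Us} for $s=m+1$. Below, $k$ ranges over a cube of side $O(Q)$ in $\Z^m$.

By the inverse theorem for $U^2$, there are a set $\mathcal H$ of pairs $(x,k)$, of large density, and frequencies $\phi(x,k)$ such that
\begin{equation}\label{coef}
Q^{-1}\Big|\sum_y\Delta_kD_x(y)\,e(\phi(x,k)y)\Big|\quad\text{is large on }\mathcal H.
\end{equation}
Average over $\mathcal H$ and expand the one factor $D_x(y+k_1+\dots+k_m)$ as an average in $n$. Each of the other factors is independent of some $k_i$. So for fixed $(x,n,y)$, Cauchy--Schwarz in $k_1,\dots,k_m$ removes them.

For $\omega\in\{0,1\}^m$ write $k^\omega=(k_i^{\omega_i})_i$, and let $\partial\phi=\sum_\omega(-1)^{|\omega|}\phi(x,k^\omega)$. After the substitution $y\to y+P(n)$ we find that
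$$\E_{k^0,k^1}Q^{-1}\sum_yN^{-1}\sum_x1_{\mathcal H}(x,k^0)\big|\E_nF(x+an)G(x+bn)e(\partial\phi\,P(n))\big|$$
is large. Here $y$ runs over $O(Q)$ values, and $F,G$ are $1$-bounded functions depending on $(k^0,k^1,y)$. By Lemma \ref{phase}, for a large proportion of the triples $(x,k^0,k^1)$ we have $(x,k^0)\in\mathcal H$ and $\partial\phi$ is major at scale $Q$.

Now pigeonhole $\partial\phi$ into an interval of length $\delta^{C'}/Q$, and fix $k^1$. On a subset of $\mathcal H$ of large density we then have $\phi=\phi_1+\dots+\phi_m+O(\delta^{C'}/Q)$ modulo $1$, where $\phi_i(x,k)$ is independent of $k_i$. For $C'$ large, \eqref{coef} persists on that subset with $\sum\phi_i$ in place of $\phi$. Squaring and averaging, we see that
$$N^{-1}Q^{-m-2}\sum_{x,y}\ \sum_{k,k_{m+1}}\Delta_{(k,k_{m+1})}D_x(y)\prod_{i\le m}e(-\phi_i(x,k)k_{m+1})$$
is large. Every factor except $D_x(y+k_1+\dots+k_{m+1})$ is independent of one of $k_1,\dots,k_{m+1}$. Cauchy--Schwarz in these variables and \eqref{mono} prove the claim.

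So \eqref{Us} holds with $s=2$. For a large proportion of $x$ there is therefore a frequency $\phi(x)$ for which
$$Q^{-1}\Big|\sum_yD_x(y)e(\phi(x)y)\Big|=Q^{-1}\Big|\sum_ye(\phi(x)y)\,\E_nF_{x,n}(y)e(\phi(x)P(n))\Big|$$
is large. By Lemma \ref{phase}, applied for a suitable $y$, the frequency $\phi(x)$ is major for a large proportion of these $x$. Pigeonhole it into an interval of length $\delta^{C'}/Q$ and let $\alpha$ be a major point of that interval.
\end{proof}

\subsection{Proof of Theorem \ref{inv}}

By tiling, it suffices to treat a box of dimensions $N\times Q$. Assume first that $h$ is $1$-bounded, with the coefficient bound relaxed to $2/Y$. Suppose that $|\Lambda(f_0,f,g,h)|\ge\delta:=Y^{-c}$ for a $1$-bounded $f_0$. We derive a contradiction when $c$ is small and $Y$ is large.

\smallskip\noindent\underline{\textsf{Step 1: $f$ and $g$ may be taken to be linear phases in $x$.}}
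For major $\alpha$, the interval $[N]$ splits into $\delta^{-O(1)}$ progressions on which $e(\alpha P(n))$ varies by at most $\delta^{C'}$. So Lemmas \ref{dual} and \ref{3ap} give the following principle. Whenever $\Lambda$ is large, the averages in $y$ of $\|f(\cdot,y)\|_{u(I)}$ and $\|g(\cdot,y)\|_{u(I)}$ are large. Here $I$ is an interval of length $O(N)$ that contains all relevant first coordinates.

Write $\Lambda=(NQ)^{-1}\sum gD'$, where $D'$ is $1$-bounded, supported in a box comparable to $\mathsf B$, and independent of $g$. Then $\Lambda(f_0,f,\overline{D'},h)$ is large. By the principle, $D'$ correlates with a function $c_2(y)e(\xi_2(y)x)$ with $|c_2|=1$. In other words, $\Lambda$ stays large when $g$ is replaced by this function. In the same way we replace $f$ by $c_1(y)e(\xi_1(y)x)$.

\smallskip\noindent\underline{\textsf{Step 2: the frequency may be taken constant.}}
Let $\zeta=a\xi_1+b\xi_2$, and let $E$ be the set of $y$ for which $\zeta(y)$ is not $K$-major at scale $N$. Suppose that the points $y\in E$ contribute at least half of $|\Lambda|$. Lemma \ref{dual}, with $1_E(y)f$ in place of $f$, then gives $y\in E$ and $\alpha$ major at scale $Q$ with $|\E_ne(\zeta(y)n+\alpha P(n))|$ large. By (Q1a), $\zeta(y)$ is major at scale $N$, with constants independent of $K$. This is impossible for a suitable $K=\delta^{-O(1)}$.

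So the points $y\notin E$ make a large contribution. Rounding $\zeta(y)$ and pigeonholing, we obtain $\zeta_0\in\R$, a point $x$, and a $1$-bounded function $v$ supported in an interval of length $O(Q)$, such that
$$Q^{-1}\Big|\sum_yv(y)\,\E_ne(\zeta_0n)h_x(y+P(n))\Big|\quad\text{is large.}$$

\smallskip\noindent\underline{\textsf{Step 3: conclusion.}}
Truncate $h_x$ to an interval $J''$ of length $O(Q)$ which is a union of dyadic intervals of length $\ell'$, and use Plancherel's theorem. By (Q1a), the multiplier $\E_ne(\zeta_0n+\alpha P(n))$ is at most $\delta^{C'}$ unless $\alpha$ is major at scale $Q$. These $\alpha$ form a set of measure at most $\delta^{-O(1)}/Q$. Hence $|\widehat h_{x,J''}(\alpha)|$ is large for one of them.

Write $\alpha=\theta+\beta$ with $\theta\in\Theta(\delta^{-O(1)})\subset\Theta(Y)$ and $|\beta|\le\delta^{-O(1)}/Q$. Splitting $J''$ into its dyadic intervals gives
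$$|\widehat h_{x,J''}(\alpha)|\lesssim Y^{-1}+|\beta|\ell'\lesssim\delta^{-O(1)}Y^{-1}.$$
This is a contradiction for small $c$.

\smallskip
For general $h$, put $K=Y^{1/p_0}$ and $h'=K^{-1}h1_{|h|\le K}$. On each dyadic $J$ of length $\ell'$, the function $h-Kh'$ has $L^1(J)$ norm at most $K/Y$. So the bounded case applies to $h'$, and we get the bound $O(KY^{-c}+K/Y)$. Take $p_0\ge2/c$ and $c_0=c/2$. \qed

\begin{proof}[Proof of Theorem \ref{minor}]
Let $J$ be dyadic with $|J|=\ell^dR^{-\kappa}$. By Lemma \ref{IW} and \eqref{basic}, $h_x-\Pi^R_Jh_x$ has $L^{p_0}(J)$ norm $O(R^{c_0/2})$. Its coefficients on $J$ at the points of $\Theta(R)$ are $O(R^4/|J|)$. Theorem \ref{inv} with $Y=R$ gives the bound $R^{-c_0/2}$.
\end{proof}

\section{The single scale estimate (II): windows that vary with the point}\label{s4}

Let $M\ge R^{10p_0}$ be a power of two, and let $I_0,J_0$ be intervals of lengths $M,M^d$. For each $y\in J_0$ let $Z(y)$ be an arbitrary interval with $|Z(y)|\ge M^2$. Let $f,g$ be $1$-bounded. For $x\in I_0$ and a trigonometric polynomial $W$ with frequencies in $\Sigma:=\Theta(2R)\setminus\Theta(R)$, put
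\begin{equation}\label{Tx}
\cT^Z_xW(y)=\E_{n\in Z(y)}f(x+an,y)\,g(x+bn,y)\,W(y+P(n)).
\end{equation}
Let $\tau_x$ be the supremum of $\|\cT^Z_xW\|_{L^1(J_0)}$ over $\|W\|_2\le1$.

\begin{proposition}\label{window}
We have $\E_{x\in I_0}\tau_x^2\lesssim R^{-c_0/20}$, uniformly in the choice of the windows $Z(y)$.
\end{proposition}

\begin{proof}
\underline{\textsf{Step 1: the extremizers are nearly bounded.}}
Choose a unimodular $c(x,y)$ such that the functional $W\mapsto\E_{y\in J_0}c(x,y)\cT^Z_xW(y)$ has norm $\tau_x$. Let $W_x$ be its Riesz representative. Then
\begin{equation}\label{riesz}
\tau_x^2=\E_{y\in J_0}c(x,y)\,\cT^Z_xW_x(y).
\end{equation}
Let $\Phi_{x,y}$ be the image under $\Pi^{2R}_{Z(y)}$ of $n\mapsto c(x,y)f(x+an,y)g(x+bn,y)$. The function $n\mapsto W(y+P(n))$ lies in $\cP(2R)$. Therefore $c(x,y)\cT^Z_xW(y)$ is the mean of $\Phi_{x,y}(n)W(y+P(n))$ over a full period in $n$. With $\E_n$ denoting that mean, it follows that
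$$W_x(u)=\E_n\Big[(\Pi^{2R}_{J_0}-\Pi^R_{J_0})\big(y\mapsto\overline{\Phi_{x,y}(n)}\big)\Big](u-P(n)).$$
Minkowski's inequality and two uses of Lemma \ref{IW} give
\begin{equation}\label{Wp}
\|W_x\|_{p_0}\lesssim R^{c_0/100}.
\end{equation}

\smallskip\noindent\underline{\textsf{Step 2: moving the window.}}
Fix $y$ and put $k(x,n)=1_{I_0}(x)c(x,y)W_x(y+P(n))$, so that $|k|\lesssim R^2$. Let
$$\Xi(y)=M^{-1}\sum_x\E_{n\in Z(y)}f(x+an,y)g(x+bn,y)k(x,n).$$
By \eqref{riesz}, $\E_x\tau_x^2=\E_y\Xi(y)$. Shift $(x,n)$ to $(x-au-bv,n+u+v)$ and average over $u,v\in[M]$. This changes $\Xi(y)$ by $O(R^2/M)$.

After the shift, the factor $f$ does not depend on $u$ and the factor $g$ does not depend on $v$. Put $k_{x,n}(u,v)=k(x-au-bv,n+u+v)$, which vanishes for all but $O(M)$ values of $x$. Cauchy--Schwarz gives
$$|\Xi(y)|^4\lesssim M^{-1}\sum_x\E_{n\in Z(y)}\|k_{x,n}\|_\square^4+R^8/M,$$
where
$$\|k\|_\square^4=\E_{u,u',v,v'\in[M]}k(u,v)\overline{k(u',v)}\,\overline{k(u,v')}k(u',v').$$
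The function $n\mapsto\|k_{x,n}\|^4_\square$ lies in $\cP((2R)^4)$, and its coefficients have $\ell^1$ norm $O(R^8)$. We may therefore replace $Z(y)$ by $[M]$ at a cost of $O(R^{12}/M)$.

\smallskip\noindent\underline{\textsf{Step 3: applying the inverse theorem.}}
Define
\begin{align*}
\gamma(y)&=\sup_{|F|,|G|\le1}\E_{x\in I_0}\big|\E_{n\in[3M]}F(x+an)G(x+bn)W_x(y+P(n))\big|,\\
\beta(y)&=\E_{x\in I_0}\E_{n\in[3M]}|W_x(y+P(n))|^8 .
\end{align*}
By \eqref{basic} and \eqref{Wp}, $\E_y\beta\lesssim R^{8c_0/100}$. Since $\Sigma$ is disjoint from $\Theta(R)$, Theorem \ref{inv} applies to $1_{I_0}(x)W_x(y)$, after normalization, with $N=3M$, $Y=R$ and $\ell'=M^d/R$. The functions $F,G$ may depend on $y$ there. Hence $\E_y\gamma\lesssim R^{c_0/100-c_0}$.

Let $n\in[M]$, and write $(x',n')=(x-au-bv,n+u+v)$. The number $x'+an'$ determines $v$, and $x'+bn'$ determines $u$. Moreover, these two numbers determine $(x',n')$, and $n'\in[3M]$. Consequently
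$$|\E_{u,v}F(v)G(u)k_{x,n}(u,v)|\lesssim\gamma(y)$$
for all $1$-bounded $F,G$. Also $\|k_{x,n}\|_{L^8}^8\lesssim\beta(y)$. Truncating three of the four factors in the box norm at height $K$, and using H\"older's inequality for the errors, we get
$$\|k_{x,n}\|_\square^4\lesssim K^3\gamma(y)+K^{-1}\beta(y)^{5/8}.$$
With $K=R^{c_0/4}$ this yields $\E_y|\Xi|^4\lesssim R^{-c_0/5}$.
\end{proof}

\part{LOW RESOLUTION: THE MULTI-SCALE ANALYSIS}

\section{The multi-scale analysis (I): stability of the resonant pair}\label{s5}

In this section $f,g$ are $1$-bounded functions on $\Z$. Fix a positive integer $\lambda$, and let $L\le R^\lambda$ be a power of two. Split $[N]$, where $N=\nu\ell$, into consecutive intervals $Z_{\ell,1},\dots,Z_{\ell,L}$ of equal length. For a dyadic $I$ of length $\ell$ and $w=(w_t)\in\cP(R)^L$ put
$$B_I(x;w)=\E_{t\in[L]}\E_{n\in Z_{\ell,t}}w_t(n)f(x+an)g(x+bn).$$
We write $\overline w=\E_tw_t$, and regard it as a constant $L$-tuple.

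\begin{theorem}[\textsf{Stability}]\label{stab}
For every $\ep>0$ there are an even $p$ and a constant $C_1$ with the following property. Let $R^{-5}\le\eta\le1$ and let $I_*$ be dyadic. There are a family $\cS$ of dyadic subintervals of $I_*$ and a set $E\subset I_*$ with
$$\sum_{I\in\cS}|I|\lesssim\eta^{-4}R^\ep|I_*|,\qquad|E|\lesssim R^{-10}|I_*|,$$
such that the following holds. Suppose that $x\notin E$ is central in a dyadic $I\subset I_*$ with $|I|\ge R^{C_1}$ and $I\notin\cS$. Then there is $I'\in\cS$ containing $I$ such that, for all $w$,
$$|B_I(x;w)-B_{I'}(x;\overline w)|\lesssim\eta R^\ep\|w\|,\qquad\|w\|:=\max_t\|w_t\|_p .$$
\end{theorem}

\subsection{A corona decomposition}

Consider a finite tree of dyadic intervals with root $K_0$, in which each non-leaf is the disjoint union of its children. Suppose that each $I$ in the tree carries a Hilbert space valued function $u_I$ on $I$ and a number $\mathsf e(I)\in[0,4]$. For a partition $\cB$ of $I$ into members of the tree put $u_\cB=\sum_{J\in\cB}u_J1_J$. Assume that always
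\begin{equation}\label{energy}
\|u_\cB-u_I\|^2_{L^2(I)}\le\mathsf e(I)-\sum_{J\in\cB}\frac{|J|}{|I|}\mathsf e(J).
\end{equation}
A \emph{region} is a set $\cR$ of non-leaves which has a largest element $K$, its \emph{top}, and which contains every member of the tree lying between one of its elements and $K$. Its \emph{bottom} consists of the children of elements of $\cR$ that are not in $\cR$. The bottom is a partition of $K$.

\begin{lemma}\label{corona}
For $0<\eta\le1$ the non-leaves can be partitioned into regions whose tops have total length $O(\eta^{-2}|K_0|)$. Each region $\cR$ is either a singleton or satisfies
$$\|u_I-u_K\|_{L^2(I)}\le\eta,\qquad\|u_I-u_\cB\|_{L^2(I)}\le\eta$$
for all $I\in\cR$ and all partitions $\cB$ of $I$ into children of elements of $\cR$.
\end{lemma}

\begin{proof}
Let $\Delta(I)\ge0$ be the right side of \eqref{energy} for the partition into children. By telescoping, $\sum_I\Delta(I)|I|\le4|K_0|$. Start with the top $K=K_0$. If $\Delta(K)>\eta^2$, let $\cR=\{K\}$. Otherwise let $\cR$ be the largest region with top $K$ all of whose elements satisfy
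$$\|u_I-u_K\|_{L^2(I)}\le\eta\qquad\text{and}\qquad\sum_{I\subset I'\subset K}\Delta(I')\le\eta^2 .$$
Repeat with the non-leaves of the bottom as new tops. The right side of \eqref{energy} is the average over $I$ of sums of $\Delta$ along chains. This gives the second asserted inequality.

It remains to bound the total length of the new tops produced by $K$.
\begin{itemize}
\item If $\Delta(K)>\eta^2$, it is at most $\eta^{-2}\Delta(K)|K|$.
\item The new tops that violate the first condition have total length at most $\eta^{-2}\sum_{I\in\cR}\Delta(I)|I|$, by \eqref{energy} for the bottom.
\item Those that violate the second have total length at most $\eta^{-2}\sum\Delta(I)|I|$, where the sum is over $\cR$ and the new tops.
\end{itemize}
Each interval occurs in boundedly many of these sums.
\end{proof}

\subsection{Decomposition into levels}

Put $U_*=R^{30\lambda+400}$ and $\sigma=\min(\ep,1)/(120\lambda+1600)$. Fix an even $p\ge24/\sigma^2$ and an integer $C_0\ge100/\sigma+10p$. The \emph{levels} are the numbers $U=\frac12,1,2,4,\dots$. The \emph{height} of $U$ is $H=\max(U,U_*)$. An interval is \emph{$H$-long} if its length is at least $H^{C_0}$.

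An \emph{atom} of level $U$ is a function
$$\alpha=D^{-\sigma}e_\xi\,\phi,\qquad\xi\in[0,1],\quad D\in[H^{10/\sigma}],\quad\phi\in\cP(D),\quad\|\phi\|_2\le1 .$$
For $U\ge1$ let $\mathcal C_U$ be $U$ times the convex hull of these atoms, and let $\mathcal C_{1/2}=\{0\}$. The restriction of $\mathcal C_U$ to an interval $I$ is compact and convex. Let $f_I^U$ be its nearest point to $f$ in $L^2(I)$, and define $g_I^U$ likewise.

For every $v\in\mathcal C_U$ we have $\operatorname{Re}\langle f-f^U_I,v-f_I^U\rangle_{L^2(I)}\le0$. Taking $v=0$ shows that $f_I^U$ and $f-f_I^U$ have $L^2(I)$ norm at most $1$. Taking $v=U\alpha$ gives
\begin{equation}\label{unif}
|\E_I(f-f_I^U)\overline\alpha|\le1/U\quad\text{for every atom }\alpha\text{ of level }U.
\end{equation}
For $U=\frac12$, \eqref{unif} holds by \eqref{basic} once $|I|\ge2H^{40/\sigma}$. In particular $\|f-f_I^U\|_{u(I)}\le1/U$. Finally, for $J\subset I$, the choice $v=f_I^U$ on $J$ gives
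$$\|f_J^U-f_I^U\|_{L^2(J)}^2\le\|f-f^U_I\|^2_{L^2(J)}-\|f-f^U_J\|^2_{L^2(J)}.$$
Thus $u_I=(f_I^U,f_I^{2U},g_I^U,g_I^{2U})$ satisfies \eqref{energy}, with $\mathsf e(I)$ the sum of the four squared distances.

For $x$ central in $I$, let $B_I^U(x;w)$ be obtained from $B_I(x;w)$ by replacing $f\otimes g$ with
\begin{equation}\label{piece}
(f_I^{2U}-f_I^U)\otimes(g-g_I^U)+(f-f_I^{2U})\otimes(g_I^{2U}-g_I^U).
\end{equation}
The sum of \eqref{piece} over $U<U'$ telescopes to $f\otimes g-(f-f_I^{U'})\otimes(g-g_I^{U'})$.

\subsection{Stability at a fixed height}

\begin{proposition}\label{level}
Let $\mathcal U$ be a set of levels with the same height $H$, and let $H^{-5}\le\eta\le1$. There is a family $\cS$ of $H$-long dyadic subintervals of $I_*$, of total length $O(|\mathcal U|\eta^{-4}|I_*|\log H)$, with the following property. If $x$ is central in an $H$-long dyadic $I\subset I_*$ with $I\notin\cS$, then $x$ is central in some $I'\in\cS$ containing $I$, and
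$$|B^U_I(x;w)-B^U_{I'}(x;\overline w)|\lesssim\eta H^{2\sigma}\|w\|\quad\text{for all }U\in\mathcal U\text{ and all }w.$$
\end{proposition}

\begin{proof}
Let $2^s=H^{\lceil50/\sigma\rceil}$. Treat separately the $s=O(\log H)$ residue classes of $\log_2|I|$ modulo $s$. In one class, the $H$-long intervals and their descendants of relative length $2^{-s}$ form a union of trees, whose non-leaves are the $H$-long intervals. Fix $U\in\mathcal U$ and normalize $\|w\|\le1$. We treat the first term of \eqref{piece}; the second is symmetric. Put
$$\varphi_I=f_I^{2U}-f_I^U,\qquad r_I=g-g_I^U .$$
These functions are bounded by $H^{12/\sigma}$. By the choice of $p$, a function with this bound and with $L^2$ norm $O(1)$ has $L^{2p/(p-2)}$ norm $O(H^\sigma)$.

\smallskip\noindent\underline{\textsf{Step 1: freezing the two functions.}}
Apply Lemma \ref{corona} to $u_I$. Consider a region $\cR$ that is not a singleton, with top $K$ and bottom $\cB$. Put
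$$\varphi=\varphi_K,\qquad r=\sum_{J\in\cB}r_J1_J .$$
Let $I\in\cR$ and let $x$ be central in $I$. Use H\"older's inequality with exponents $p$, $2$ and $2p/(p-2)$, together with \eqref{basic} for the $w_t$. It shows that replacing $\varphi_I\otimes r_I$ by $\varphi\otimes r$ costs $O(\eta H^\sigma)$.

Write $\varphi=\sum_ic_iD_i^{-\sigma}e_{\xi_i}\phi_i$ as a finite combination of atoms with $\sum|c_i|\le3U$. By \eqref{basic}, the terms with $D_i>H^{8/\sigma}$ have total $L^2(I)$ norm $O(H^{-7})$. We discard them at a cost of $O(RH^{-7})=O(\eta)$. For the remaining terms, $D_i':=|ab|RD_i\le H^{10/\sigma}$.

\smallskip\noindent\underline{\textsf{Step 2: a bounded martingale.}}
Let $\xi_i'=a\xi_i/b$. For $J\in\cR\cup\cB$ let $\Gamma_J(i)$ be the linear functional
$$\psi\mapsto\E_J\,r\,e_{\xi_i'}\psi\quad\text{on the Hilbert space }\cP(D_i').$$
For $J\in\cB$, \eqref{unif} gives $\|\Gamma_J(i)\|\le(D_i')^\sigma/U$. By averaging, the same bound holds for $J\in\cR$. So $\Gamma_J=(\Gamma_J(i))_i$ is a martingale, and it is bounded in the Hilbert norm
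$$\|\Gamma_J\|^2:=U\sum_i|c_i|(D_i')^{-2\sigma}\|\Gamma_J(i)\|^2\le3 .$$
Apply Lemma \ref{corona} again, now on the tree $\cR\cup\cB$, to the constant functions $\Gamma_J$ with $\mathsf e(J)=3-\|\Gamma_J\|^2$. If $I$ lies in a non-singleton subregion with top $K'$, then the average of $\|\Gamma_J-\Gamma_{K'}\|$ over the children $J$ of $I$ is at most $2\eta$.

\smallskip\noindent\underline{\textsf{Step 3: evaluation.}}
Let $I$ be such an interval, with $|I|=\ell$. Substitute $z=x+bn$, and put
\begin{gather*}
\widetilde Z_t=\{x+bn+j:n\in Z_{\ell,t},\ 0\le j<|b|\},\\
\psi_{i,t}(z)=|b|\,1_{b\mid z-x}\;w_t\Big(\frac{z-x}b\Big)\,\phi_i\Big(x+a\,\frac{z-x}b\Big).
\end{gather*}
The $\widetilde Z_t$ are disjoint subintervals of $I$ of equal length, and their total length is $\gtrsim|I|$. The function $\psi_{i,t}$ lies in $\cP(D_i')$ and is linear in $w_t$. By H\"older's inequality, $\|\psi_{i,t}\|_2\lesssim H^\sigma$. The frozen average equals
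$$\E_t\sum_ic_iD_i^{-\sigma}e((\xi_i-\xi_i')x)\ \E_{\widetilde Z_t}\,r\,e_{\xi_i'}\psi_{i,t}.$$
Up to a proportion $O(L2^{-s})$, the interval $\widetilde Z_t$ is a union of children $J$ of $I$. The remaining points contribute $O(L2^{-s}H^{25/\sigma})=O(\eta)$. On a child $J$ the inner average is $\Gamma_J(i)\psi_{i,t}$. By Cauchy--Schwarz and $\sum|c_i|\le3U$,
$$\sum_i|c_i|D_i^{-\sigma}\big|(\Gamma_J(i)-\Gamma_{K'}(i))\psi_{i,t}\big|\lesssim H^\sigma R^\sigma\|\Gamma_J-\Gamma_{K'}\|.$$
Now average over $t$ and $J$. The frozen average differs by $O(\eta H^{2\sigma})$ from
$$\E_t\sum_ic_iD_i^{-\sigma}e((\xi_i-\xi_i')x)\,\Gamma_{K'}(i)\psi_{i,t}.$$
This expression does not involve $I$, and it depends on $w$ only through $\overline w$.

\smallskip\noindent\underline{\textsf{Step 4: the family $\cS$.}}
Let $\cS_0$ consist of all tops from both applications of Lemma \ref{corona}, for both terms of \eqref{piece} and all $U\in\mathcal U$. In one residue class its total length is $O(|\mathcal U|\eta^{-4}|I_*|)$.

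For each $K\in\cS_0$ add every $H$-long member $I'\subset K$ of the tree which misses the middle half of every member $I''$ with $I'\subsetneq I''\subset K$. Those lying $j$ generations below $K$ have total length at most $2^{-j}|K|$. So the resulting family $\cS$ obeys the required bound.

Let $x$ be central in $I\notin\cS$. Let $K$ be the smallest element of $\cS_0$ in the tree of $I$ that contains $I$. Let $I'$ be the largest member of the tree between $I$ and $K$ in which $x$ is central. Then $I'\in\cS$, and so $I'\ne I$. By minimality of $K$, the intervals $I$ and $I'$ lie in a common subregion of each of the decompositions, and that subregion is not a singleton. Apply Steps 1--3 to $(I,w)$ and to $(I',\overline w)$.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}

Let $U\ge U_*$, so that $H=U$. For $x$ central in $I$, let $\mathsf m_I(x)$ be the supremum of $|B_I^U(x;w)|$ over $\|w\|\le1$. Put $\mathsf m_I(x)=0$ for other $x$. Each term of \eqref{piece} has a factor with $u(I)$ norm at most $1/U$. Expanding $w_t$ in characters and using Lemma \ref{3ap} for each window and each character, we obtain
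\begin{equation}\label{high}
\E_{x\in I}\mathsf m_I(x)\lesssim L^2R^3U^{-2/3}.
\end{equation}
Apply Proposition \ref{level} with $\mathcal U=\{U\}$ and $\eta=U^{-1/10}$. With the supremum taken over $U$-long intervals, it gives
$$\E_{x\in I_*}\sup_I\mathsf m_I(x)\lesssim U^{-1/10+2\sigma}+U^{2/5}(\log U)L^2R^3U^{-2/3}\lesssim L^2R^3U^{-1/15}.$$

Let $C_1=C_0(30\lambda+400)$. For $|I|\ge R^{C_1}$ let $U(I)>U_*$ be the least level with $U(I)^{C_0}>|I|$. Then $B_I$ is the sum of the $B_I^U$ with $U<U(I)$ and of a remainder formed with $(f-f_I^{U(I)})\otimes(g-g_I^{U(I)})$. The remainder satisfies \eqref{high} with $U=U(I)$, and each value of $U(I)$ arises from $O(1)$ lengths. Define
$$\mathcal E(x)=\sup_I\sup_{\|w\|\le1}\Big|B_I(x;w)-\sum_{U<U_*}B_I^U(x;w)\Big|,$$
where $I$ runs over the dyadic subintervals of $I_*$ with $|I|\ge R^{C_1}$ in which $x$ is central. Summing the bounds above, we get
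$$\E_{I_*}\mathcal E\lesssim L^2R^3U_*^{-1/15}\le R^{-20}.$$
Put $E=\{\mathcal E>R^{-5}\}$. The $O(\log R)$ levels below $U_*$ all have height $U_*$, and $U_*^{2\sigma}\le R^{\ep/2}$. Proposition \ref{level} for these levels provides $\cS$. \qed

\section{The multi-scale analysis (II): treatment of the oscillatory component}\label{s6}

\subsection{Freezing the weights}

This subsection applies to both components in \eqref{W}. Write $W_{x,J}$ for either polynomial and $h^\bullet_{R,\ell}$ for the corresponding function. We have $W_{x,J}\in\cP(2R)$, $\|W_{x,J}\|_2\le4$ and $\|W_{x,J}\|_\infty\lesssim R$.

Put $\lambda=d(\kappa+10)$, $L=R^\lambda$ and $M=R^{C_2}$. The integer $C_2\ge10p_0$ is fixed in Section \ref{s7}, and $C_*$ is large in terms of $C_2$ and of the constants $C_1$ that occur below. Tile $I_*\times J_*$ by dyadic \emph{blocks} $I_0\times J_0$ of dimensions $M\times M^d$.

For $y\in J_0$ let $y_0$ be the left endpoint of $J_0$, and let $n_{\ell,t}$ be the left endpoint of $Z_{\ell,t}$. Let $J(\ell,t)$ be the dyadic interval of length $\ell^d(2R)^{-\kappa}$ that contains $y_0+P(n_{\ell,t})$. Define $w_\ell=(w_{\ell,t})_t\in\cP(2R)^L$ by
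$$w_{\ell,t}(n)=W_{x,J(\ell,t)}(y+P(n)).$$
If $n\in Z_{\ell,t}$ and $y+P(n)\notin J(\ell,t)$, then $y+P(n)$ lies within $O(\ell^d/L)$ of one of $O(R^\kappa)$ dyadic endpoints. An interval of length $u\ge1$ contains $P(n)$ for $O(u^{1/d})$ values of $n$. So these exceptional $n$ form a proportion $O(R^\kappa L^{-1/d})=O(R^{-10})$ of $[N]$. Therefore
\begin{equation}\label{freeze}
A_N(f,g,h^\bullet_{R,\ell})(x,y)=B_I(x;w_\ell)+O(R^{-9}).
\end{equation}
Here $I\ni x$ is dyadic of length $\ell$, and $B_I$ is formed with $f(\cdot,y)$ and $g(\cdot,y)$.

We shall apply Theorem \ref{stab} for each $y$, with $2R$ in place of $R$. Call the resulting objects $\cS(y)$ and $E(y)$. The points with $x\in E(y)$ contribute $O(R^{-9})$ to either theorem, and we discard them.

\subsection{Proof of Theorem \ref{osc}}

Take $\ep=1$ and $\eta=R^{-4}$. The family $\cS(y)$ then has total length $O(R^{17}|I_*|)$. Since $\|w_\ell\|\lesssim R$, the error in Theorem \ref{stab} is $O(R^{-2})$. We consider only points with $\chi_\ell(x,y)=1$.

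\smallskip\noindent\underline{\textsf{Case 1: $I\notin\cS(y)$.}}
It suffices to show that $\|\overline{w_\ell}\|_\infty\lesssim R^{-8}$. Fix $\theta\in\Theta(R)$. Let $c$ be the step function equal to $\widehat{W^{osc}_{x,J}}(\theta)$ on each $J$. By the count above,
$$\E_t\widehat{W^{osc}_{x,J(\ell,t)}}(\theta)=\E_{n\in[N]}c(y+P(n))+O(R^{-10}).$$
The function $c$ is bounded and has mean zero on each $J^+$. So it has a primitive of size $O(\ell^dR^{-\kappa})$. Along the curve $y+P(\cdot)$ it has $O(R^\kappa)$ jumps, so the average may be replaced by an integral at a cost of $O(R^\kappa/N)$.

Take $\rho=R^{-10}$. On $[\rho N,N]$ the function $|P'|$ is monotone and $\gtrsim(\rho N)^{d-1}$. Integration by parts bounds the average by $O(\rho+R^{-\kappa}\rho^{1-d})=O(R^{-10})$. Now sum over $\theta$.

\smallskip\noindent\underline{\textsf{Case 2: $I\in\cS(y)$.}}
Let $\overline J\ni y$ be dyadic of length $\ell^d$, and put
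$$\mathrm{osc}(I\times\overline J)^2=\E_{x\in I}\E_{J\subset\overline J}\|W^{osc}_{x,J}\|_2^2,\qquad|J|=\ell^d(2R)^{-\kappa}.$$
The map $J\mapsto\Pi_J^Rh_x$ is a bounded martingale in $\cP(R)$. Each $W^{osc}_{x,J}$ is a sum of $\kappa$ consecutive increments of it. By orthogonality, summing over all $\ell$ and all rectangles,
$$\sum\mathrm{osc}(I\times\overline J)^2\,|I||\overline J|\lesssim|I_*||J_*|.$$

The rectangles with $\mathrm{osc}>R^{-20d}$ thus have total area $O(R^{40d}|I_*||J_*|)$. On each $J^+$, the coefficients of $h^{osc}_{R,\ell}$ at $\Theta(R^\kappa)$ are $O(R^{\kappa+3}/|J|)$. Indeed, the diagonal term vanishes because $c$ has mean zero, and the other terms oscillate on each $J$. So Theorem \ref{inv} applies, with $Y=\nu^dR^\kappa$ and $\ell'=|J^+|$, to $h^{osc}_{R,\ell}$ divided by a multiple of $R$. These rectangles contribute $O(R^{40d+1-c_0\kappa})=O(R^{-1})$.

For the other rectangles take $\rho=R^{-20}$. Each $J$ contains $y+P(n)$ for $O(\rho^{1-d}N|J|/|\overline J|)$ values $n\in[\rho N,N]$. Hence, for every central $y\in\overline J$,
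$$\E_{x\in I}|A_N(f,g,h^{osc}_{R,\ell})(x,y)|\lesssim R\big(\rho+\rho^{1-d}\,\mathrm{osc}(I\times\overline J)\big)\lesssim R^{-19}.$$
Summing over $I\in\cS(y)$ gives a contribution $O(R^{-2})$. \qed

\section{The multi-scale analysis (III): treatment of the arithmetic component}\label{s7}

Now $W_{x,J}=W^{ar}_{x,J}$. Put $c_1=c_0/50$, $\ep=c_1/100$ and $\eta=R^{-c_1/8}$, and let $p$ be given by Theorem \ref{stab}. Fix an even $q\ge\max(p,(\lambda+4)/\ep)$, and let $C_2=10\max(q,p_0)$.

\subsection{The entropy of the weights}

Let $\overline J_\ell\supset J_0$ be dyadic of length $\ell^d$. In this section $\ell$ runs only over the scales for which $J_0$ lies in the middle half of $\overline J_\ell$; for the other scales $\chi_\ell=0$. Given $x,J_0,t$, let $\mathcal W$ be the set of the polynomials $W_{x,J(\ell,t)}$. Let $\mathsf n(\rho)$ be the largest size of a subset of $\mathcal W$ that is $\rho$-separated in $\|\cdot\|_2$.

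\begin{lemma}\label{entropy}
For all $x,t$ and $0<\rho\le4$ we have $\E_{J_0\subset J_*}\mathsf n(\rho)\lesssim\rho^{-2}\log R$.
\end{lemma}

\begin{proof}
The formula \eqref{W} defines a bounded martingale $J\mapsto W_{x,J}$ on all dyadic intervals of the lengths concerned. Descend along the intervals $\overline J_\ell$. Stop at the first one, and again whenever the value has moved by at least $\rho/4$ since the last stop. The increments between stops are orthogonal, so the mean number of stops is $O(\rho^{-2})$.

Next, $J(\ell,t)\subset\overline J_\ell$. For fixed $\ell$ and $t$, each interval $J$ occurs as $J(\ell,t)$ for at most $|J|/|J_0|$ choices of $J_0$. Each martingale increment lies between the lengths $|J(\ell,t)|$ and $\ell^d$ for $O(\log R)$ values of $\ell$. Hence
$$\E_{J_0}\sum_\ell\|W_{x,J(\ell,t)}-W_{x,\overline J_\ell}\|_2^2\lesssim\log R .$$
So, on average, all but $O(\rho^{-2}\log R)$ elements of $\mathcal W$ lie at distance less than $\rho/2$ from a stopping value.
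\end{proof}

\begin{lemma}\label{size}
The function $\Omega(x,y)=\max_\ell\|w_\ell\|$ satisfies $\E_*\Omega^2\lesssim R^{2\ep}$.
\end{lemma}

\begin{proof}
By \eqref{basic} and Lemma \ref{IW}, every $W\in\mathcal W$ satisfies
$$\E_{y\in J_0}\|W(y+P(\cdot))\|_q^q\lesssim\|W\|_q^q\lesssim R .$$
Replacing $\mathcal W$ by a maximal $R^{-1}$-separated subset changes $\Omega$ by $O(1)$. Summing over that subset and over $t$, we get from Lemma \ref{entropy} that $\E_*\Omega^q\lesssim LR^4\le R^{\ep q}$.
\end{proof}

\begin{proposition}[\textsf{A maximal estimate for one window}]\label{chain}
Fix $t$. To each pair $(I_0,y)$ assign an interval $Z$ with $|Z|\ge M^2$. Then, in the notation of \eqref{Tx},
$$\E_*\max_\ell|\cT_x^ZW_{x,J(\ell,t)}(y)|\lesssim R^{-c_1}.$$
\end{proposition}

\begin{proof}
Fix $x$ and $J_0$. For $0\le j\le2\log_2R$ let $\mathcal W_j$ be a maximal $2^{-j}$-separated subset of $\mathcal W$, and let $\mathcal W_{-1}=\{0\}$. To each $W\in\mathcal W_j$ attach $W'\in\mathcal W_{j-1}$ with $\|W-W'\|_2\lesssim2^{-j}$. By Khintchine's inequality,
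$$\E_{y\in J_0}\max_{W\in\mathcal W_j}|\cT^Z_x(W-W')|\lesssim\E_\pm\Big\|\cT^Z_x\sum_{W\in\mathcal W_j}\pm(W-W')\Big\|_{L^1(J_0)}\lesssim\tau_x\,2^{-j}\,\mathsf n(2^{-j})^{1/2}.$$
Every element of $\mathcal W$ is uniformly within $O(R^{-1})$ of an element of the finest net. Sum over $j$ and average over $x$ and $J_0$. Cauchy--Schwarz, Proposition \ref{window} and Lemma \ref{entropy} give the bound $O(R^{-c_0/40}\log^2R+R^{-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{ar}}

For each pair $(I_0,y)$, list as $I^1,I^2,\dots$ the intervals of $\cS(y)$ that contain $I_0$ and have length at least $R^{C_*}$. The mean length of this list is $O(\eta^{-4}R^\ep)$. So it exceeds $j_*:=\eta^{-6}R^\ep$ for a proportion $O(\eta^2)$ of the pairs. We have $|B_I(x;w_\ell)|\lesssim\Omega$ by \eqref{basic}. By Cauchy--Schwarz and Lemma \ref{size}, those pairs contribute $O(\eta R^\ep)$.

Consider one of the other pairs, a point $x\in I_0\setminus E(y)$, and a scale with $\chi_\ell(x,y)=1$. There are two possibilities.
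\begin{itemize}
\item If $I=I^j$ for some $j$, then
$$|B_I(x;w_\ell)|\le\E_t|\cT_x^{Z}W_{x,J(\ell,t)}(y)|\qquad\text{with }Z=Z_{|I^j|,t}.$$
\item Otherwise Theorem \ref{stab} provides $j$ with
$$|B_I(x;w_\ell)|\le\E_t|\cT_x^{Z}W_{x,J(\ell,t)}(y)|+O(\eta R^\ep\Omega)\qquad\text{with }Z=[\nu|I^j|].$$
\end{itemize}
For fixed $j$ and $t$, both windows depend only on $(I_0,y)$, and both have length at least $M^2$. Where $I^j$ does not exist, we choose the windows arbitrarily. Apply Proposition \ref{chain} for each $t$ and each $j\le j_*$, and recall \eqref{freeze} and Lemma \ref{size}. We obtain
$$\E_*\max_\ell\chi_\ell|A_N(f,g,h^{ar}_{R,\ell})|\lesssim\eta^{-6}R^{\ep-c_1}+\eta R^{2\ep}+R^{-9}\lesssim R^{-c_1/10}.$$
This proves Theorem \ref{ar}, and completes the proof of Theorems \ref{main} and \ref{char}. \qed

\end{document}
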